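\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\So}{\mathbb{S}_0}
\newcommand{\I}{\mathbb{I}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
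\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rea}{Re}

\begin{document}
\title[Non-uniqueness for the Beris--Edwards model]{Non-uniqueness of Leray--Hopf solutions of the unforced fully-coupled Navier--Stokes/Q-tensor system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the three-dimensional Beris--Edwards model for nematic liquid crystals are not unique, even in the absence of external forces and under the strong energy inequality. For every alignment parameter $\xi\notin\{0,-3\}$, all values of the other material constants, and arbitrary mixed Dirichlet and Neumann data on a bounded domain, a dense set of finite-energy initial data gives rise to a continuum of solutions. For $\xi$ near $1$ and small dissipation the same happens for a physically admissible radial hedgehog in a fluid at rest. The mechanism is a hydrodynamic instability of the self-similar solution that describes the melting of a hedgehog. The instability is established without computer assistance. It is converted into non-uniqueness by a degree argument that uses only the regularity of weak solutions.
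\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the uniqueness of weak solutions in the model of Beris and Edwards \cite{BE} for the flow of a nematic liquid crystal. The unknowns are a velocity $u$, a pressure $p$, and an order parameter $Q$ with values in the space $\So$ of symmetric traceless $3\times3$ matrices. In a bounded domain $\Omega\subset\R^3$ they solve
\begin{equation}\label{sys}
\begin{split}
\p_tu+(u\cdot\nabla)u+\nabla p&=\dive\bigl(\nu(Q)D(u)\bigr)+\dive\Sigma(Q,H),\\
\dive u&=0,\\
\p_tQ+(u\cdot\nabla)Q-S(\nabla u,Q)&=\Gamma H.
\end{split}
\end{equation}
Here $D(u)$ and $W(u)$ are the symmetric and skew parts of $\nabla u=(\p_ju_i)_{ij}$. With $M=Q+\frac13\I$,
\begin{equation}\label{tensors}
\begin{split}
H&=\lambda\Delta Q-aQ+b\bigl(Q^2-\tfrac13|Q|^2\I\bigr)-c|Q|^2Q,\\
\Sigma(Q,H)&=QH-HQ-\lambda\nabla Q\odot\nabla Q-\xi(MH+HM)+2\xi(Q:H)M,\\
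S(\nabla u,Q)&=\bigl(\xi D(u)+W(u)\bigr)M+M\bigl(\xi D(u)-W(u)\bigr)-2\xi(Q:\nabla u)M.
\end{split}
\end{equation}
The constants $\Gamma,\lambda,c$ are positive and $a,b,\xi$ are real. The parameter $\xi$ measures how strongly the molecules are aligned by a straining flow. We prescribe initial values $(u_0,Q_0)$ and the boundary conditions
\begin{equation}\label{bc}
u=0\ \text{ on }\p\Omega,\qquad Q=Q_D\ \text{ on }\Gamma_D,\qquad \p_nQ=Q_N\ \text{ on }\Gamma_N,
\end{equation}
where $\p\Omega$ is the disjoint union of the closed sets $\Gamma_D$ and $\Gamma_N$, either of which may be empty. The energy of the system is
\[
E(u,Q)=\int_\Omega\Bigl(\frac12|u|^2+\frac\lambda2|\nabla Q|^2+f_B(Q)\Bigr)\dd x-\lambda\int_{\Gamma_N}Q_N:Q\dd\mathcal H^2,
\]
with $f_B(Q)=\frac a2|Q|^2-\frac b3\tr Q^3+\frac c4|Q|^4$.

Global weak solutions in the whole space were first constructed by Paicu and Zarnescu \cite{PZ1,PZ2} for $\xi=0$ and for small $\xi$; see \cite{ZSX} for general $\xi$. Abels, Dolzmann and Liu \cite{ADL} treated \eqref{sys}--\eqref{bc} for every $\xi$. They obtained global weak solutions and, for more regular data, unique solutions for a short time. Further results on strong solutions are in \cite{ADL2,HHW}. Uniqueness of weak solutions was proved in the plane by De Anna and Zarnescu \cite{DZ}. In three dimensions one has weak--strong uniqueness \cite{YZ} and, for $\xi=0$, partial regularity \cite{DHW}. These works leave open whether three-dimensional weak solutions are determined by their data.

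For the Navier--Stokes equations, Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from the linear instability of a forward self-similar solution. Albritton, Bru\'e and Colombo carried this out with an external force \cite{ABC}, also in bounded domains \cite{ABC2}. The unforced problem in $\R^3$ was settled by Hou, Wang and Yang \cite{HWY} with a computer-assisted proof; further constructions are given in \cite{CIJP,HQSZ}. If $\xi=0$, then $Q\equiv0$ reduces \eqref{sys} to the Navier--Stokes equations, so these examples carry over. If $\xi\ne0$, then $Q\equiv0$ forces $D(u)=0$ and they do not. For director models, non-uniqueness is known for the harmonic map heat flow \cite{GGM} and for the simplified Ericksen--Leslie system \cite{GHL}. There the constraint that the director has unit length is essential, and \eqref{sys} has no such constraint. We know of no example of non-uniqueness for \eqref{sys} with $\xi\neq0$.

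Here we give such examples, without forcing. The starting point is that \eqref{sys} has non-trivial spherically symmetric solutions, in which the elastic force is balanced by the pressure. At small scales the bulk potential is negligible, and a radial hedgehog melts according to the heat equation while the fluid stays at rest. This is an explicit self-similar solution. We show that the stress generated by the melting can make it unstable. The instability is caused by the flow, since without it the linearized equation is the heat equation. It is thus different from the static instability of the hedgehog found by Gartland and Mkaddem \cite{GM}, which is caused by the bulk potential.

Throughout, $\p\Omega$ is of class $C^3$, $Q_D\in H^{3/2}(\Gamma_D;\So)$, $Q_N\in H^{1/2}(\Gamma_N;\So)$, and
\begin{equation}\label{visc}
\nu\in C^1(\So),\qquad 0<c_0\le\nu\le c_1<\infty .
\end{equation}
The phase space is $\mathcal X=\{(u,Q)\in L^2_\sigma(\Omega)\times H^1(\Omega;\So):Q|_{\Gamma_D}=Q_D\}$.

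\begin{definition}\label{def:weak}
Let $(u_0,Q_0)\in\mathcal X$. A pair $(u,Q)$ with
\[
u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_{0,\sigma}),\qquad Q\in C_w([0,T];H^1)\cap L^2(0,T;H^2)
\]
for all $T>0$ is a \emph{weak solution} with data $(u_0,Q_0)$ if the following holds.
\begin{enumerate}
\item $(u,Q)(0)=(u_0,Q_0)$, and \eqref{sys} holds in the sense of distributions, the first equation being tested with divergence free fields.
\item \eqref{bc} holds for almost every $t$.
\item For $t'=0$ and almost every $t'>0$, and for all $t\ge t'$,
\[
E(u(t),Q(t))+\int_{t'}^t\!\int_\Omega\bigl(\nu(Q)|D(u)|^2+\Gamma|H|^2\bigr)\le E(u(t'),Q(t')).
\]
\end{enumerate}
\end{definition}

This is the class of \cite{ADL}, with the strong form of the energy inequality and with the boundary term that belongs to $Q_N$ included in $E$. Put
\[
N(x)=n\otimes n-\tfrac13\I,\qquad n=x/|x|.
\]

\begin{definition}\label{def:data}
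The data $(u_0,Q_0)$ \emph{contain a hedgehog of amplitude $A$} if $u_0\in H^1_{0,\sigma}\cap W^{1,\infty}$ and, for some ball $B_R(x_0)\Subset\Omega$, one has $Q_0=AN(\cdot-x_0)$ in $B_R(x_0)$, $Q_0\in H^2(\Omega\setminus \overline{B_{R/2}(x_0)})$, and $Q_0$ satisfies \eqref{bc}.

The data \emph{branch} if for every sufficiently small $T>0$ there is a continuum of weak solutions with these data whose values at time $T$ are pairwise different.
\end{definition}

Our first result places no restriction on the size of the material constants.

\begin{theorem}[Non-uniqueness for arbitrary material constants]\label{thmA}
Suppose that $\xi\notin\{0,-3\}$ and that $\nu(OQO^T)=\nu(Q)$ for all $O\in \mathrm O(3)$. There is $A_0>0$, depending only on $\xi,\Gamma,\lambda,c_0,c_1$, such that all data containing a hedgehog of amplitude $A$ with
\[
|A|\ge A_0,\qquad A\,\xi\,(3+\xi)>0
\]
branch. In particular, the data that branch are dense in $\mathcal X$.
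\end{theorem}

The amplitude in Theorem~\ref{thmA} is large, so the eigenvalues of $Q_0$ leave the physical interval $(-\frac13,\frac23)$. Our second result shows that non-uniqueness also occurs inside this interval, which for a hedgehog means $-\frac12<A<1$.

\begin{theorem}[Non-uniqueness for physically admissible data]\label{thmB}
For $0<k_0\le k_1$ there is $\eps_0>0$ with the following property. If
\[
|\xi-1|<\eps_0,\qquad \bigl|A-\tfrac{19}{34}\bigr|<\eps_0,\qquad \Gamma^2\lambda<\eps_0,\qquad k_0\le\frac{\nu}{\Gamma\lambda}\le k_1,
\]
then all data containing a hedgehog of amplitude $A$ branch.
\end{theorem}

\begin{remark}\upshape
(i) Both theorems apply to a ball centered at $0$ with radial anchoring $Q_D=AN$ and data $(0,AN)$. Since $f_B$ is semiconvex, at most one weak solution has $u\equiv0$ on $(0,T)$. All the others set the fluid in motion and break the spherical symmetry.

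(ii) The data satisfy $Q_0\in L^\infty$ and $\nabla Q_0\in L^{3,\infty}$, which is critical for the scaling of \eqref{sys}. We make no claim about data without a singular point, about $\xi\in\{0,-3\}$, or about a local energy inequality for the solutions.
\end{remark}

Section~\ref{sec:nonlin} shows that linear instability of the melting hedgehog implies branching. The strategy, including the idea of prescribing the unstable component at a final time, is that of \cite{JS,HWY}. Those proofs use a contraction in spaces of regular functions. The system \eqref{sys} is quasilinear, and estimates for higher derivatives under \eqref{bc} are delicate, see \cite{ADL}. We use instead a relative energy inequality, a rescaling argument, and the Brouwer degree for Galerkin approximations.

Sections~\ref{sec:large} and~\ref{sec:phys} prove the instability. As in \cite{ABC}, dissipation is treated as a perturbation of an ideal problem. For the latter we use an energy principle of the kind familiar from plasma physics \cite{BFKK} and from the Rayleigh--Taylor instability \cite{GT}. In the setting of Theorem~\ref{thmA} the fastest modes have wave number $|A|^{1/2}$ and there is no limit operator. We find a gap in the ideal spectrum by counting eigenvalues and use it to build a Chetaev function.

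\section{Preliminaries}

\subsection{Notation}
We write $A:B=\tr(A^TB)$ for matrices and $(\nabla Q\odot\nabla Q)_{ij}=\p_iQ:\p_jQ$. The $L^2$ product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. The index $\sigma$ marks the usual spaces of divergence free fields, and $C_w$ denotes weakly continuous functions.

Replacing $t$ by $\Gamma\lambda t$ and $u$ by $u/(\Gamma\lambda)$ gives a system of the same form in which $\Gamma\lambda=1$. The new viscosity is $\nu/(\Gamma\lambda)$ and the new elastic constant is $1/(\Gamma^2\lambda)$. We use this normalization from now on and write
\[
H=\lambda G,\qquad G=\Delta Q+L(Q),
\]
where $L$ is a polynomial of degree three. The bulk constants will not appear again, and $c,C$ denote generic positive constants.

\subsection{An algebraic identity}
Define
\[
B(Q)\varphi=-(\varphi\cdot\nabla)Q+S(\nabla\varphi,Q),
\]
and let $B'(Q)[q]\varphi$ be its derivative with respect to $Q$ in the direction $q$. For $Q\in H^2$ and $\varphi\in H^1_{0,\sigma}$, the cancellation property \cite[Section 2]{ADL} reads $-(\Sigma(Q,H),\nabla\varphi)=(H,B(Q)\varphi)$. Hence \eqref{sys} takes the form
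\begin{equation}\label{weak}
\begin{split}
\tfrac{\mathrm d}{\mathrm dt}(u,\varphi)&=(u\otimes u,\nabla\varphi)-(\nu(Q)D(u),D(\varphi))+\lambda(G,B(Q)\varphi),\\
\p_tQ&=B(Q)u+G.
\end{split}
\end{equation}
Since $S$ is quadratic in $Q$ and $\|\nabla q\|_{L^3}+\|q\|_{L^\infty}\le C\|q\|_{H^1}^{1/2}\|q\|_{H^2}^{1/2}$, we have
\begin{equation}\label{Bdiff}
\|(B(Q+q)-B(Q))\varphi\|\le C\|\nabla\varphi\|\Bigl((1+\|Q\|_{L^\infty})\|q\|_{H^1}^{1/2}\|q\|_{H^2}^{1/2}+\|q\|_{H^1}\|q\|_{H^2}\Bigr).
\end{equation}
It follows that weak solutions satisfy $\p_tQ\in L^1_{\rm loc}([0,\infty);L^2)$, and that \eqref{weak} holds for all $\varphi\in H^1_{0,\sigma}$. We also use the bound $\|B(Q)\varphi\|\le C(1+\|Q\|_{H^1}^2)\|\varphi\|_{W^{1,\infty}}$.

\subsection{Galerkin approximations}
We recall the scheme of \cite[Section 3]{ADL}. Let $\varphi_i\in W^{1,\infty}$ be the Stokes eigenfunctions. Let $e_i\in H^2(\Omega;\So)$ be the eigenfunctions of $-\Delta$ with the homogeneous form of \eqref{bc}. Denote by $P_n$ and $\pi_n$ the $L^2$ projections onto the first $n$ of them, and fix $\widetilde Q\in H^2$ satisfying \eqref{bc}. The $n$th approximation with data $(u_0,Q_0)\in\mathcal X$ is the pair $u^n\in\operatorname{ran}P_n$, $Q^n\in\widetilde Q+\operatorname{ran}\pi_n$ with initial value $(P_nu_0,\widetilde Q+\pi_n(Q_0-\widetilde Q))$ that solves the following equations. The first equation of \eqref{weak} holds for $\varphi\in\operatorname{ran}P_n$ with $\pi_nG^n$ in place of $G$, and $\p_tQ^n=\pi_n(B(Q^n)u^n+G^n)$.

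\begin{lemma}\label{galerkin}
The approximations exist globally and depend continuously on the data. Suppose that $n_k\to\infty$ and $(u_0^k,Q_0^k)\to(u_0,Q_0)$ in $\mathcal X$. Then a subsequence of the $n_k$th approximations with data $(u_0^k,Q_0^k)$ converges to a weak solution with data $(u_0,Q_0)$. The convergence is in the weak topology of $L^2\times H^1$, uniformly on bounded time intervals.
\end{lemma}

\begin{proof}
The equations are locally Lipschitz ordinary differential equations, and
\[
\tfrac{\mathrm d}{\mathrm dt}E(u^n,Q^n)+\int_\Omega\nu(Q^n)|D(u^n)|^2+\lambda\|\pi_nG^n\|^2=0 .
\]
As $E\ge c(\|u\|^2+\|Q\|_{H^1}^2)-C$, the first assertion follows.

The projected data converge to $(u_0,Q_0)$ in $L^2\times H^1$. So $u^n$ is bounded in $L^\infty L^2\cap L^2H^1$ and $Q^n$ in $L^\infty H^1$. The identity $\Delta(Q^n-\widetilde Q)=\pi_nG^n-\pi_n(\Delta\widetilde Q+L(Q^n))$ bounds $Q^n$ in $L^2H^2$. For fixed $i$ the derivatives of $(u^n,\varphi_i)$ and $(Q^n,e_i)$ are bounded in $L^2(0,T)$. This gives uniform weak convergence of a subsequence. By compact embeddings, $u^n\to u$ in $L^2L^2$ and $Q^n\to Q$ in $L^2H^1\cap L^\infty L^4$. Consequently $\pi_nG^n\rightharpoonup G$ and $B(Q^n)\varphi_i\to B(Q)\varphi_i$ in $L^2L^2$, and we can pass to the limit in the equations and in \eqref{bc}. Along a further subsequence the energies converge at $t'=0$ and at almost every $t'>0$. The energy inequality follows by lower semicontinuity.
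\end{proof}

\subsection{The melting hedgehog}
On $\R^3\times(0,\infty)$ let
\[
Q_*(\cdot,t)=A\,e^{t\Delta}N,\qquad \rho=(|x|^2+t)^{1/2}.
\]
The tensor $N$ is homogeneous of degree zero and smooth away from $0$. Hence $Q_*$ is self-similar and
\begin{equation}\label{decay}
|\nabla^kQ_*|\le C_k\,\rho^{-k},\qquad k\ge0 .
\end{equation}
The entries of $|x|^2N$ are harmonic quadratic polynomials. On products of these with radial functions the heat flow acts as the radial heat flow in $\R^7$. Writing $|x|^{-2}=\int_0^\infty e^{-y|x|^2}\dd y$, we obtain $Q_*=AF(|x|/\sqrt t)N$ with
\[
F(r)=\frac{r^2}4\int_0^1(1-y)^{3/2}e^{-yr^2/4}\dd y=1-\frac32\int_0^1(1-y)^{1/2}e^{-yr^2/4}\dd y .
\]
In particular, for $r>0$,
\begin{equation}\label{F}
\frac{c\,r^2}{1+r^2}\le F<1,\qquad 0<F'\le\frac{Cr}{(1+r^2)^2},\qquad |F''|\le\frac C{(1+r^2)^2}.
\end{equation}

\begin{lemma}\label{equil}
Let $\zeta\in C_c^\infty(\R^3)$ be radial. Then $(\zeta\Delta Q_*,B(Q_*)\varphi)=0$ for all divergence free $\varphi\in H^1(\R^3)$.
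\end{lemma}

\begin{proof}
After an integration by parts, the left-hand side is the product of $\varphi$ with a smooth compactly supported vector field. This field is $\mathrm O(3)$-equivariant. It is therefore radial, and so it is a gradient.
\end{proof}

Thus $(0,Q_*)$ solves \eqref{weak} in $\R^3$ when $L$ is omitted.

\subsection{The linearized system}
Let $\HH=L^2_\sigma(\R^3)\times\dot H^1(\R^3;\So)$, with norm $\|(v,q)\|_\HH^2=\|v\|^2+\lambda\|\nabla q\|^2$. Let $\VV$ be the subspace on which $\nabla v,\Delta q\in L^2$. Put $B_*=B(Q_*)$ and $K(q,\varphi)=(\Delta Q_*,B'(Q_*)[q]\varphi)$. The linearization at $(0,Q_*)$ is
\begin{equation}\label{lin}
\begin{split}
\tfrac{\mathrm d}{\mathrm dt}(v,\varphi)&=-(\nu(Q_*)D(v),D(\varphi))+\lambda(\Delta q,B_*\varphi)+\lambda K(q,\varphi),\\
\p_tq&=B_*v+\Delta q,
\end{split}
\end{equation}
for divergence free $\varphi$. By \eqref{decay} and Hardy's inequality, $\|B_*\varphi\|\le C\|\nabla\varphi\|$. Moving all derivatives away from $q$, or away from $\varphi$, gives in the same way
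\begin{equation}\label{K}
|K(q,\varphi)|\le C\|\rho^{-2}q\|\,\|\nabla\varphi\|,\qquad |K(q,\varphi)|\le C\|\nabla q\|\,\|\rho^{-2}\varphi\| .
\end{equation}
Test the second equation of \eqref{lin} with $-\lambda\Delta q$ and the first with $v$. The terms containing $B_*$ cancel, and $w=(v,q)$ satisfies
\begin{equation}\label{linenergy}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|w\|_\HH^2+\int\nu(Q_*)|D(v)|^2+\lambda\|\Delta q\|^2=\lambda K(q,v).
\end{equation}
So \eqref{lin} is given by a bounded form on $\VV$ that satisfies G\aa rding's inequality, locally uniformly in $t>0$. By Lions' theorem \cite[\S26]{Wloka}, every initial value in $\HH$ at a time $t'>0$ has a unique solution in $L^2_{\rm loc}\VV$. This solution is continuous in $\HH$ and satisfies \eqref{linenergy}. Let $U(t,t')$ be the solution operator, and set
\[
\mathcal R_t(v,q)=\bigl(\sqrt t\,v(\sqrt t\,\cdot),\,q(\sqrt t\,\cdot)\bigr),\qquad \|\mathcal R_tw\|_\HH^2=t^{-1/2}\|w\|_\HH^2 .
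\]
By scale invariance, $\cT(\tau)=\mathcal R_{e^\tau}U(e^\tau,1)$ is a strongly continuous semigroup on $\HH$. We denote its generator by $\cL$. We call the hedgehog \emph{unstable} if the growth bound of $\cT$ is positive.

\begin{lemma}\label{split}
Suppose that the hedgehog is unstable. Then there are $\kappa\in(0,\frac18)$, $\eta>0$, and a projection $\cP$ that commutes with $\cT$ and has finite-dimensional range $\HH_u\neq\{0\}$, such that for $\tau\ge0$
\[
\|\cT(\tau)(1-\cP)\|\le Ce^{(\kappa-\eta)\tau},\qquad \|(\cT(\tau)|_{\HH_u})^{-1}\|\le Ce^{-(\kappa+\eta)\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{linenergy} and \eqref{K},
\[
\|\cT(\tau)w\|_\HH^2\le e^{-\tau/2}\Bigl(\|w\|_\HH^2+C\int_1^{e^\tau}\|\rho^{-2}q(t)\|^2\dd t\Bigr).
\]
The map $w\mapsto\rho^{-2}q\in L^2L^2$ is compact. Indeed, $q$ is bounded in $L^\infty\dot H^1$, $\p_tq$ is bounded in $L^2L^2$, and Hardy's inequality controls the tails. Thus the essential norm of $\cT(\tau)$ is at most $e^{-\tau/4}$. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum of $\cL$ in $\{\Rea z\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and these determine all non-negative growth rates. Choose $\kappa\in(0,\frac18)$ smaller than every positive real part of an eigenvalue. Let $\cP$ be the Riesz projection for $\{\Rea z>\kappa\}$.
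\end{proof}

\section{From linear instability to non-uniqueness}\label{sec:nonlin}

\begin{prop}\label{branch}
If the hedgehog of amplitude $A$ is unstable, then all data that contain it branch.
\end{prop}

We fix such data, with $x_0=0$. Constants in this section may depend on the data and on the parameters of the system, but not on the times $s,t,T\le1$ or on the solution.

\subsection{The approximate solution}
Choose radial cut-off functions $\chi\in C_c^\infty(B_R)$ and $\zeta\in C_c^\infty(B_{R/2})$ with $\chi=1$ on $B_{R/2}$ and $\zeta=1$ on $B_{R/4}$. Let
\[
\Qb(t)=Q_0+\chi\,(Q_*(t)-AN).
\]
Then $\Qb(t)\in H^2$ satisfies \eqref{bc} and equals $Q_*(t)$ in $B_{R/2}$. Moreover $\Qb(t)\to Q_0$ in $H^1$ as $t\to0$. By \eqref{decay} and Hardy's inequality, for $v\in H^1_{0,\sigma}$,
\begin{equation}\label{Qbar}
\begin{gathered}
\|\Qb\|_{L^\infty}+\|\Qb\|_{H^1}+\|(1-\zeta)\Delta\Qb\|+\|\p_t\Qb-\Delta\Qb\|\le C,\\
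\|\Delta\Qb\|+\|\p_t\Qb\|\le Ct^{-1/4},\qquad\|B(\Qb)v\|\le C\|\nabla v\| .
\end{gathered}
\end{equation}
For a pair $(u,Q)$ we write
\[
v=u-u_0,\qquad q=Q-\Qb,\qquad \cW(t)=\mathcal R_t\bigl(v(t),\chi q(t)\bigr)\in\HH,
\]
where functions are extended by zero. On $\HH$ we use the seminorm
\[
|(v,q)|_\flat=\|(1+|x|^2)^{-1}q\|+\|\cP(v,q)\|_\HH .
\]
It is continuous along weakly convergent sequences.

Smooth compactly supported pairs are dense in $\HH$. So there is a linear map $\iota$ from $\HH_u$ into these pairs with $\cP\iota z=z$. For small $s>0$, an \emph{$s$-solution} is a weak solution on $[s,\infty)$ with initial value
\begin{equation}\label{sdata}
(u_0,\Qb(s))+\mathcal R_s^{-1}\iota z,\qquad z\in\HH_u,\quad\|z\|_\HH\le2s^\kappa .
\end{equation}
Here $s$ is so small that the perturbation is supported in $B_{R/4}$, and thus $\cW(s)=\iota z$. By the energy inequality, all $s$-solutions satisfy $\|u(t)\|+\|Q(t)\|_{H^1}\le C$.

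\subsection{A priori estimates}
Set
\[
e=\|v\|^2+\|q\|_{H^1}^2,\qquad m=\|\nabla v\|^2+\|q\|_{H^2}^2 .
\]

\begin{lemma}[Relative energy]\label{rel}
There is $T_0>0$ with the following property. If $s\le T\le T_0$ and an $s$-solution satisfies $|\cW(t)|_\flat\le t^\kappa$ on $[s,T]$, then
\[
e(t)+\int_s^tm\le Ct^{\frac12+2\kappa}\qquad\text{for }t\in[s,T].
\]
\end{lemma}

\begin{proof}
\textit{Step 1: The inequality.} Let $E_0(Q)=\frac\lambda2\|\nabla Q\|^2-\lambda\int_{\Gamma_N}Q_N:Q$. Since $\Qb$ satisfies \eqref{bc},
\[
\tfrac12\|v\|^2+\tfrac\lambda2\|\nabla q\|^2=E(u,Q)-\int_\Omega f_B(Q)-(u,u_0)+\tfrac12\|u_0\|^2-E_0(\Qb)+\lambda(\Delta\Qb,q).
\]
As $\p_t\Qb$ is smooth with compact support, the last two terms together have the derivative $\lambda(\p_t\Qb,\Delta q)+\lambda(\Delta\Qb,\p_tQ)$. The energy inequality and \eqref{weak} give
\[
\Bigl[\tfrac12\|v\|^2+\tfrac\lambda2\|\nabla q\|^2+\int_\Omega f_B(Q)\Bigr]_s^t\le\int_s^t(I_1+\lambda I_2+\lambda I_3),
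\]
where
\begin{gather*}
I_1=-\int_\Omega\nu(Q)|D(u)|^2-\tfrac{\mathrm d}{\mathrm dt}(u,u_0),\qquad I_3=(\Delta\Qb,B(Q)u),\\
I_2=-\|G\|^2+(\p_t\Qb,\Delta q)+(\Delta\Qb,G).
\end{gather*}

\textit{Step 2: Estimates of the terms.} The quantities $e$, $\|L(Q)\|$ and $\|B(Q)u_0\|$ are bounded. In particular $\|G\|\le C(t^{-1/4}+m^{1/2})$. Korn's inequality and \eqref{weak} with $\varphi=u_0$ yield
\[
I_1\le-c\|\nabla v\|^2+C(t^{-1/4}+m^{1/2}).
\]
Inserting $G=\Delta\Qb+\Delta q+L(Q)$ and using \eqref{Qbar}, we find
\[
I_2=-\|\Delta q+L(Q)\|^2-(\Delta\Qb,L(Q))+(\p_t\Qb-\Delta\Qb,\Delta q)\le-\tfrac12\|\Delta q\|^2+Ct^{-1/4}.
\]
By \eqref{Bdiff} and \eqref{Qbar},
\begin{equation}\label{Bv}
\|B(Q)v\|\le C(1+m^{1/2}+e^{1/4}m).
\end{equation}
We split
\[
I_3=(\Delta\Qb,B(Q)u_0)+((1-\zeta)\Delta\Qb,B(Q)v)+(\zeta\Delta Q_*,B(Q)v).
\]
The first two terms are bounded by \eqref{Qbar} and \eqref{Bv}. In the third we expand
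\[
B(Q)v=B_*v+B'(Q_*)[q]v-2\xi(q:\nabla v)q .
\]
The first summand contributes nothing, by Lemma~\ref{equil}. The second is estimated as in \eqref{K}. For the last we use $\|\rho^{-2}\|_{L^6}\le Ct^{-3/4}$. Hence
\[
I_3\le C\bigl(t^{-1/4}+m^{1/2}+e^{1/4}m\bigr)+Cm^{1/2}\bigl(\|\rho^{-2}\chi q\|+t^{-3/4}e\bigr).
\]
The bound in $H^1\subset L^6$ shows that the increments of $\int f_B(Q)$ and of $\|q\|^2$ over $[s,t]$ are at most
\[
C\int_s^t(\|\p_tQ\|+\|\p_t\Qb\|)\le C\int_s^t\bigl(t'^{-1/4}+m^{1/2}+e^{1/4}m\bigr)\dd t',
\]
where we used \eqref{Bv} again.

\textit{Step 3: Conclusion.} Elliptic regularity gives $m\le C(1+\|\nabla v\|^2+\|\Delta q\|^2)$. By Young's inequality,
\[
e(t)+\int_s^tm\le C\bigl(e(s)+t^{3/4}\bigr)+C\int_s^t\bigl(\|\rho^{-2}\chi q\|^2+e^{1/4}m+t'^{-3/2}e^2\bigr)\dd t' .
\]
We have $e(s)\le Cs^{1/2+2\kappa}$ and, by scaling, $\|\rho^{-2}\chi q\|^2\le t^{-1/2}|\cW(t)|_\flat^2\le t^{-1/2+2\kappa}$. Since $\kappa<\frac18$, it follows that
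\[
e(t)+\int_s^tm\le Y(t):=C_1t^{\frac12+2\kappa}+C\int_s^t\bigl(e^{1/4}m+t'^{-3/2}e^2\bigr)\dd t' .
\]
The function $Y$ is continuous. As long as $Y(t)\le2C_1t^{1/2+2\kappa}$, the last integral is at most $C(t^{1/8}+t^{2\kappa})t^{1/2+2\kappa}$. For small $T_0$ this bound on $Y$ therefore persists on $[s,T]$.
\end{proof}

The next lemma says that the unstable component at the final time controls the whole history.

\begin{lemma}\label{apriori}
There are $\delta,T_1>0$ with the following property. If $s\le T\le T_1$ and an $s$-solution satisfies $\max_{[s,T]}t^{-\kappa}|\cW(t)|_\flat=1$, then $\|\cP\cW(T)\|_\HH>\delta T^\kappa$.
\end{lemma}

\begin{proof}
Otherwise there are $s_k\le T_k\to0$ and $s_k$-solutions for which the maximum equals $1$ and $T_k^{-\kappa}\cP\cW_k(T_k)\to0$. Let the maximum be attained at $t_k$.

\textit{Step 1: Rescaling.} Put $\eps_k=t_k^\kappa$. For the $k$th solution define
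\[
w_k(t)=(v_k,q_k)(t)=\eps_k^{-1}\mathcal R_{t_k}(v,\chi q)(t_kt),\qquad t\in J_k=[s_k/t_k,T_k/t_k].
\]
Then $|w_k(1)|_\flat=1$. We may assume that the endpoints of $J_k$ converge to $t_-\in[0,1]$ and $t_+\in[1,\infty]$. Lemma~\ref{rel} gives
\begin{equation}\label{wk}
\|w_k(t)\|_\HH^2+\int_{s_k/t_k}^t\bigl(\|\nabla v_k\|^2+\|\Delta q_k\|^2\bigr)\le Ct^{\frac12+2\kappa}.
\end{equation}
Let $Q_k=Q_*+\eps_kq_k$ and $\hat v_k=v_k+\eps_k^{-1}\sqrt{t_k}\,u_0(\sqrt{t_k}\,\cdot)$. Then $\hat v_k-v_k\to0$ in $W^{1,\infty}$. On any fixed ball, for large $k$, \eqref{weak} and Lemma~\ref{equil} give
\begin{align*}
\p_tq_k&=B(Q_k)\hat v_k+\Delta q_k+\eps_k^{-1}t_kL(Q_k),\\
\tfrac{\mathrm d}{\mathrm dt}(v_k,\varphi)&=\eps_k(\hat v_k\otimes\hat v_k,\nabla\varphi)-(\nu(Q_k)D(\hat v_k),D(\varphi))\\
&\quad+\lambda\bigl(\Delta q_k+\eps_k^{-1}t_kL(Q_k),B(Q_k)\varphi\bigr)+\lambda\eps_k^{-1}\bigl(\Delta Q_*,(B(Q_k)-B_*)\varphi\bigr)
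\end{align*}
for $\varphi\in C^\infty_{c,\sigma}$.

\textit{Step 2: The limit.} By \eqref{wk}, the right-hand sides, tested with fixed smooth functions, are bounded in $L^2$ on compact subsets of $(0,\infty)$. Extend $w_k$ by constants outside $J_k$. A subsequence then converges weakly in $\HH$, locally uniformly in $t>0$, to a weakly continuous function $w$. We have $Q_k-Q_*=O(\eps_k)$ in $L^\infty H^1$, locally in space and time. So $B(Q_k)\varphi\to B_*\varphi$ in $L^\infty L^2$, $(B(Q_k)-B_*)\hat v_k\to0$ in $L^1_{\rm loc}$, and $\nu(Q_k)\to\nu(Q_*)$ boundedly in measure. Thus $w$ is a distributional solution of \eqref{lin} on $(t_-,t_+)$ that belongs to $L^2_{\rm loc}\VV$. By density of test functions in $\VV$ and uniqueness, $\widehat w(\tau)=\mathcal R_{e^\tau}w(e^\tau)$ is an orbit of $\cT$ between $\tau_\pm=\log t_\pm$. It satisfies
\[
\|\widehat w(\tau)\|_\HH\le Ce^{\kappa\tau},\qquad|\widehat w(0)|_\flat=1 .
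\]

\textit{Step 3: Contradiction.} If $\tau_+<\infty$, then $\cP\widehat w(\tau_+)=0$ by assumption, and hence $\cP\widehat w\equiv0$. If $\tau_+=\infty$, the same conclusion follows from the growth bound and Lemma~\ref{split}. If $\tau_->-\infty$, then $\widehat w(\tau_-)$ lies in the range of $\iota$, on which $\cP$ is injective. So $\widehat w\equiv0$. If $\tau_-=-\infty$, Lemma~\ref{split} gives $\|\widehat w(0)\|_\HH\le Ce^{\eta\tau}$ for all $\tau<0$. In both cases $\widehat w(0)=0$, which is impossible.
\end{proof}

\subsection{Proof of Proposition~\ref{branch}}
Fix $T\le T_1$ and $y\in\HH_u$ with $\|y\|_\HH\le\delta$. It suffices to find a weak solution with data $(u_0,Q_0)$ and
\begin{equation}\label{target}
\cP\cW(T)=T^\kappa y .
\end{equation}

Fix $s<T$. Let $\cW^n(t;z)$ be associated with the $n$th Galerkin approximation that starts at time $s$ from \eqref{sdata}. The functions
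\[
\Phi^n(z,t)=\max_{s\le t'\le t}t'^{-\kappa}|\cW^n(t';z)|_\flat,\qquad \Psi^n(z,t)=t^{-\kappa}\cP\cW^n(t;z)-\frac{t-s}{T-s}\,y
\]
are continuous. Consider the bounded, relatively open subset
\[
\mathcal U^n=\{(z,t):\|z\|_\HH<2s^\kappa,\ \Phi^n(z,t)<1\}
\]
of $\HH_u\times[s,T]$. As $n\to\infty$, the affine maps $\cW^n(s;\cdot)$ converge to $\iota$. This has two consequences for large $n$. First, $\Phi^n>1$ when $\|z\|_\HH=2s^\kappa$, so $\Phi^n=1$ on the relative boundary of $\mathcal U^n$. Second, $\Psi^n(\cdot,s)$ is an affine map close to $z\mapsto s^{-\kappa}z$, and its only zero is close to $0$. So its degree on the slice $\{t=s\}$ of $\mathcal U^n$ is $1$.

For large $n$, $\Psi^n$ has no zero on the relative boundary of $\mathcal U^n$. Otherwise Lemma~\ref{galerkin} would produce an $s$-solution and a time $t\le T$ with $\max_{[s,t]}t'^{-\kappa}|\cW(t')|_\flat=1$ and $\|\cP\cW(t)\|_\HH\le\delta t^\kappa$. This contradicts Lemma~\ref{apriori}. By the homotopy invariance of the Brouwer degree, for all large $n$ there is $z$ with $\|z\|_\HH<2s^\kappa$ and $\cP\cW^n(T;z)=T^\kappa y$.

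Now take $s_k\to0$, and choose such an approximation with $n_k\ge k$ for each $k$. The data \eqref{sdata} converge to $(u_0,Q_0)$ in $\mathcal X$. Apply Lemma~\ref{galerkin} to the approximations shifted in time by $s_k$. The limit is a weak solution with data $(u_0,Q_0)$. It satisfies \eqref{target}, because the weak convergence is uniform in time and the limit is weakly continuous. \qed

\section{Large amplitudes and proof of Theorem~\ref{thmA}}\label{sec:large}

In this section $\xi\notin\{0,-3\}$, $\nu$ is $\mathrm O(3)$-invariant, $A\xi(3+\xi)>0$, and $\alpha=|A|$ is large. Constants depend only on $\xi,\lambda,c_0,c_1$.

\begin{prop}\label{instA}
For large $\alpha$ the growth bound of $\cT$ is at least $c\alpha^2$.
\end{prop}

The unstable flows rotate each sphere $\{|x|=r\}$ rigidly, with an angular velocity that depends on $r$. In physical terms, the melting puts the director under compression and it buckles.

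\subsection{Reduction to one dimension}
On $\sL_0=L^2((0,\infty),r^2\dd r)$, with product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$, let
\[
\cA=-\p_r^2-\frac2r\p_r+\frac6{r^2}.
\]
This is $-\Delta$ restricted to spherical harmonics of degree two. Let $\sL_k$ be the homogeneous space with norm $\|g\|_k=\|\cA^{k/2}g\|$ and product $(\cdot,\cdot)_k$. Since $\|g\|_1^2=\|g'\|^2+6\|g/r\|^2$, multiplication by a function $\omega$ has norm at most $C\sup(|\omega|+r|\omega'|)$ on $\sL_1$ and on $\sL_{-1}$.

For $\mathbf e\in\R^3$ put $X=\mathbf e\times n$, $Y=X\otimes n+n\otimes X$ and $Z=X\otimes n-n\otimes X$. Consider the pairs
\begin{equation}\label{ansatz}
v=\theta(r)\,\mathbf e\times x,\qquad q=\psi(r)\,Y,\qquad\text{and put}\quad s=\tfrac12r\theta'.
\end{equation}
They form exactly the linear families $\mathbf e\mapsto(v,q)$ that are $\mathrm O(3)$-equivariant when $O$ acts on $\mathbf e$ by $(\det O)O\mathbf e$. To see this, evaluate at $x$ and use the rotations and reflections that fix $x$. The system \eqref{lin} commutes with $\mathrm O(3)$, so it preserves the form \eqref{ansatz}. From now on $|\mathbf e|=1$. We have $\langle s,\chi\rangle=-\frac12\langle r\theta,\chi'+3\chi/r\rangle$ and $\|\chi'+3\chi/r\|=\|\chi\|_1$. Hence $\|s\|_{-1}=\frac12\|r\theta\|$, every $s\in\sL_{-1}$ occurs, and
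\[
\|(v,q)\|_\HH^2=\tfrac{32\pi}3\bigl(\|s\|_{-1}^2+\tfrac\lambda2\|\psi\|_1^2\bigr).
\]

Write $Q_*=fN$ and $\Delta Q_*=hN$, and define
\[
\gamma=\tfrac13\bigl(2\xi+(3+\xi)f\bigr),\qquad\beta=\tfrac13\bigl(3-\xi+4\xi f\bigr).
\]
We have $D(v)=sY$ and $W(v)=\theta\,[\mathbf e\times]+sZ$, where $[\mathbf e\times]$ is the matrix of $x\mapsto\mathbf e\times x$. Both $Q_*$ and $q$ are equivariant under rotations about $\mathbf e$. So in $B$ and $B'$ the transport term cancels the commutator with $\theta\,[\mathbf e\times]$. With $M=Q_*+\frac13\I$ one checks
\begin{gather*}
[Z,N]=Y,\qquad YM+MY=\tfrac13(2+f)Y,\qquad N:Y=0,\\
N:[Z,Y]=-|Y|^2,\qquad N:Y^2=\tfrac16|Y|^2,\qquad N:M=\tfrac23f .
\end{gather*}
These give
\[
B_*v=\gamma sY,\qquad N:B'(Q_*)[q]v=-\beta s\psi|Y|^2 .
\]
Also $\Delta q=-(\cA\psi)Y$, since the entries of $r^2Y$ are harmonic quadratic polynomials. Testing \eqref{lin} with fields of the form \eqref{ansatz}, we obtain
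\begin{equation}\label{red0}
\p_ts=-\tfrac12\cA\bigl(\nu_*s+\lambda\gamma(\cA-V)\psi\bigr),\qquad\p_t\psi=\gamma s-\cA\psi,
\end{equation}
where $\nu_*=\nu(Q_*)$ and $V=-h\beta/\gamma$.

From now on the coefficients are taken at $t=1$, where $f=AF$ and $h=-\frac12rf'$. By the sign condition on $A$, the two summands of $\gamma$ have the same sign. With \eqref{F} we get
\begin{equation}\label{coef}
\begin{gathered}
c\Bigl(1+\frac{\alpha r^2}{1+r^2}\Bigr)\le|\gamma|\le C\alpha,\qquad\frac{|\gamma'|}{r}+|\gamma''|\le\frac{C\alpha|\gamma|}{1+\alpha r^2},\\
(1+r^2)|V|+r|V'|\le C\alpha,\qquad V\ge c\alpha\ \text{ on }[1,2].
\end{gathered}
\end{equation}
The last bound holds because $\beta/\gamma\to4\xi/(3+\xi)$ on $[1,2]$ as $\alpha\to\infty$, and this number has the sign of $A$. We note two consequences. If $\psi=\gamma g$, then
\begin{equation}\label{interp}
\|\psi\|^2=\langle\gamma\psi,g\rangle\le C\alpha\|\psi\|_1\|g\|_{-1}.
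\end{equation}
Moreover,
\begin{equation}\label{comm}
\gamma\cA(\phi/\gamma)=\cA\phi+\mathcal C\phi\qquad\text{with}\quad\|\mathcal C\phi\|\le C\alpha^{1/2}\|\phi\|_1 .
\end{equation}
Indeed, the coefficient of $\phi'$ in $\mathcal C\phi$ is $2\gamma'/\gamma=O(\alpha^{1/2})$. The coefficient of $\phi$ is $\gamma''/\gamma-2(\gamma'/\gamma)^2+2\gamma'/(r\gamma)=O(\alpha^{1/2}/r)$.

\subsection{The ideal operator}
In the Hilbert space $\sL_{-1}$ consider the form
\[
\fa(g,g)=\tfrac\lambda2\bigl(\|\psi\|_1^2-\langle V\psi,\psi\rangle\bigr),\qquad\psi=\gamma g,\quad g\in\sL_{-1}\cap\sL_1 .
\]
By \eqref{interp},
\begin{equation}\label{coerc}
\fa(g,g)\ge\tfrac\lambda4\|\psi\|_1^2-C\alpha^4\|g\|_{-1}^2 .
\end{equation}
So $\fa$ is closed and bounded below. It defines the self-adjoint operator $\cH=\frac\lambda2\cA\gamma(\cA-V)\gamma$.

\begin{lemma}[Spectral gap]\label{gap}
The bottom of the spectrum of $\cH$ is $-\mu^2$ with $c\alpha^2\le\mu\le C\alpha^2$. There are numbers $\frac9{10}\mu\le\mu_-<\mu_+\le\mu$ with $\mu_+-\mu_-\ge c\alpha^{3/2}$ such that $\cH$ has no spectrum in $(-\mu_+^2,-\mu_-^2)$. The spectral projection $\Pi$ for $(-\infty,-\mu_+^2]$ is non-zero and has finite rank.
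\end{lemma}

\begin{proof}
The upper bound for $\mu$ follows from \eqref{coerc}. For the lower bound, fix $0\neq\eta\in C_c^\infty(1,2)$ and take $g=\cA(\eta\cos kr)$ with $k$ large. Then $\|g\|_{-1}\le Ck$, $\|g\|\ge ck^2$ and $\|g\|_1\le Ck^3$. So $\fa(g,g)\le C\alpha^2k^6-c\alpha^3k^4$. If $k^2$ is a small fixed multiple of $\alpha$, this is at most $-c\alpha^4\|g\|_{-1}^2$.

Next we count eigenvalues. By \eqref{coef} and \eqref{interp}, there is $r_1$, independent of $\alpha$, with
\[
\int_{r_1}^\infty V\psi^2r^2\dd r\le Cr_1^{-2}\alpha^2\|\psi\|_1\|g\|_{-1}\le\tfrac12\|\psi\|_1^2+\tfrac{\mu^2}\lambda\|g\|_{-1}^2 .
\]
Suppose that $\fa(g,g)<-\frac12\mu^2\|g\|_{-1}^2$ for all $g\ne0$ in some subspace. Then $\phi=r\psi$ satisfies
\[
\int_0^{r_1}\phi'^2\dd r\le\|\psi\|_1^2<C\alpha\int_0^{r_1}\phi^2\dd r .
\]
Comparison with the Neumann problem on $(0,r_1)$ shows that the subspace has dimension at most $C\alpha^{1/2}$. So the spectrum below $-\frac12\mu^2$ consists of at most $C\alpha^{1/2}$ eigenvalues. The pigeonhole principle yields the gap.
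\end{proof}

\begin{lemma}[Bounds for the fastest modes]\label{modes}
Let $g\in\operatorname{ran}\Pi$ with $\|g\|_{-1}=1$, and let $\chi=\cA^{-1}g$. Then $\chi/\gamma\in\sL_{-1}$ and
\[
\|g\|\le C\alpha^{1/2},\qquad\|\chi/\gamma\|\le C\alpha^{-3/2},\qquad\|\chi\|+\|r\chi'\|\le C .
\]
\end{lemma}

\begin{proof}
Put $\psi=\gamma g$, $\tilde g=-\cH g$ and $\tilde\chi=\cA^{-1}\tilde g$. The map $g\mapsto\tilde g$ is a bijection of $\operatorname{ran}\Pi$, and $\|\tilde g-\mu^2g\|_{-1}\le\frac15\mu^2$. We use this as follows. Let $\mathfrak b$ be a non-negative symmetric bilinear form on $\operatorname{ran}\Pi$, and let $g$ maximize $\mathfrak b(g,g)$ on the unit sphere. Then
\begin{equation}\label{max}
\mathfrak b(\tilde g,g)\ge\tfrac45\mu^2\,\mathfrak b(g,g).
\end{equation}

\textit{Step 1: Unweighted bounds.} From $\fa(g,g)\le0$, \eqref{coerc} and \eqref{interp} we get $\|\psi\|_1\le C\alpha^2$ and $\|\psi\|\le C\alpha^{3/2}$. The definition of $\cH$ gives
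\begin{equation}\label{eig}
\tfrac\lambda2\gamma(\cA-V)\psi=-\tilde\chi .
\end{equation}
The left-hand side is in $\sL_{-1}$ and the right-hand side is in $\sL_1$. So $\tilde\chi$, $\tilde\chi/\gamma$ and $\cA\psi$ lie in $\sL_{-1}\cap\sL_1\subset\sL_0$. By bijectivity, so do $\chi$ and $\chi/\gamma$. Pair \eqref{eig} with $\cA g$ and use \eqref{comm}:
\[
\tfrac\lambda2\langle\cA\psi-V\psi,\cA\psi+\mathcal C\psi\rangle+\langle\tilde g,g\rangle=0 .
\]
Since $\|V\psi\|+\|\mathcal C\psi\|\le C\alpha^{5/2}$, we obtain
\[
\tfrac\lambda4\|\cA\psi\|^2+\langle\tilde g,g\rangle\le C\alpha^5 .
\]
By \eqref{max} with $\mathfrak b=\langle\cdot,\cdot\rangle$, we have $\|g\|^2\le C\alpha$ for the maximizer, and hence for every unit vector $g$. Then $|\langle\tilde g,g\rangle|\le C\alpha^5$ and $\|\cA\psi\|\le C\alpha^{5/2}$. Now \eqref{eig} gives $\|\tilde\chi/\gamma\|\le C\alpha^{5/2}$. The inverse of $g\mapsto\tilde g$ has norm at most $C\alpha^{-4}$. Therefore $\|\chi/\gamma\|\le C\alpha^{-3/2}$ and $\|\chi\|\le C\alpha^{-1/2}$.

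\textit{Step 2: The weighted bound.} Let $\omega=\min(r,r_2)$ with $r_2>0$. Since $|\omega'|\le1$ and $\omega^2|V|\le C\alpha$,
\[
\fa(g,\omega^2g)=\tfrac\lambda2\bigl(\|\omega\psi\|_1^2-\|\omega'\psi\|^2-\langle\omega^2V\psi,\psi\rangle\bigr)\ge-C\alpha^4 .
\]
On the other hand $\fa(g,\omega^2g)=-(\omega^2\tilde\chi,\chi)_1$. Hence
\[
\langle\omega\tilde\chi',\omega\chi'\rangle\le C\alpha^4+6\|\tilde\chi\|\|\chi\|+2\|\tilde\chi\|\|\omega\chi'\|\le C\alpha^4(1+\|\omega\chi'\|).
\]
By \eqref{max} we conclude that $\|\omega\chi'\|\le C$, uniformly in $r_2$. Let $r_2\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{instA}}
Choose $g_0\in\operatorname{ran}\Pi\setminus\{0\}$. Solve \eqref{red0} with $s=\mu_+g_0$ and $\psi=\gamma g_0$ at $t=1$. The solution satisfies $s\in C\sL_{-1}\cap L^2\sL_0$ and $\psi\in C\sL_1\cap L^2\sL_2$ on compact time intervals. By the second equation of \eqref{red0}, also $\psi\in C^1\sL_{-1}$.

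We pass to similarity variables, that is, to the orbit of $\cT$, and keep the names $s,\psi$. With $g=\psi/\gamma$ and $\Lambda=\frac12r\p_r$,
\begin{equation}\label{red}
\begin{aligned}
\p_\tau s&=-\cH g+F_1,&\qquad F_1&=(\Lambda+1)s-\tfrac12\cA(\nu_*s),\\
\p_\tau g&=s+F_2,&\qquad F_2&=\gamma^{-1}(\Lambda\psi-\cA\psi).
\end{aligned}
\end{equation}
The regularity above justifies the identities below in the original variables. The terms containing $\Lambda$ only record the rescaling. In particular, $(\Lambda\phi,\phi)_k$ stands for a fixed multiple of $\|\phi\|_k^2$.

\textit{Step 1: A positive definite energy.} Let
\[
\mathcal E(s,g)=\|s\|_{-1}^2+\fa(g,g)+2\mu_-^2\|g\|_{-1}^2,\qquad\cD=\|s\|^2+\|\cA\psi\|^2+\alpha^4\|g\|^2 .
\]
Since $2\mu_-^2\ge\frac85\mu^2$, \eqref{coerc} and \eqref{interp} show that
\[
\|s\|_{-1}^2+\|\psi\|_1^2+\alpha\|\psi\|^2+\alpha^4\|g\|_{-1}^2\le C\mathcal E .
\]
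By \eqref{red},
\[
\mathcal E'=4\mu_-^2(s,g)_{-1}+2(F_1,s)_{-1}+2\fa(F_2,g)+4\mu_-^2(F_2,g)_{-1}.
\]
Here $2(F_1,s)_{-1}\le-c_0\|s\|^2+C\mathcal E$. By \eqref{coef}, $|\langle V\psi,\Lambda\psi\rangle|\le C\alpha\|\psi\|^2$ and $\|V\psi\|^2\le C\alpha\mathcal E$. So
\[
2\fa(F_2,g)=\lambda\langle(\cA-V)\psi,\Lambda\psi-\cA\psi\rangle\le-\tfrac\lambda2\|\cA\psi\|^2+C\alpha\mathcal E .
\]
Next, $\gamma^{-1}\Lambda\psi=\Lambda g+(\Lambda\gamma/\gamma)g$, and $\Lambda\gamma/\gamma$ is a multiplier on $\sL_{-1}$ of norm at most $C$. By \eqref{comm},
\[
(\gamma^{-1}\cA\psi,g)_{-1}=\langle g,g+\mathcal C\cA^{-1}g\rangle\ge\tfrac12\|g\|^2-C\alpha\|g\|_{-1}^2 .
\]
Altogether,
\begin{equation}\label{Eprime}
\mathcal E'\le4\mu_-^2(s,g)_{-1}-c\cD+C\alpha\mathcal E .
\end{equation}

\textit{Step 2: The fastest modes.} Let $\hat g\in\operatorname{ran}\Pi$ be a unit vector and $\hat\chi=\cA^{-1}\hat g$. The adjoint of $\Lambda$ in $\sL_0$ is $-\Lambda-\frac32$. Lemma~\ref{modes} gives
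\begin{align*}
|(F_1,\hat g)_{-1}|&\le C\|s\|\bigl(\|\hat\chi\|+\|r\hat\chi'\|+\|\hat g\|\bigr)\le C\alpha^{1/2}\|s\|,\\
|(F_2,\hat g)_{-1}|&\le C\|g\|\bigl(\|\hat\chi\|+\|r\hat\chi'\|\bigr)+\|\cA\psi\|\,\|\hat\chi/\gamma\|\le C\alpha^{-3/2}\cD^{1/2}.
\end{align*}
Thus $s_u=\Pi s$ and $g_u=\Pi g$ solve $s_u'=-\cH g_u+\Pi F_1$ and $g_u'=s_u+\Pi F_2$, with
\[
\|\Pi F_1\|_{-1}+\alpha^2\|\Pi F_2\|_{-1}\le C(\alpha\cD)^{1/2}.
\]
Define
\begin{gather*}
\mathcal E_u=\mathcal E(s_u,g_u),\qquad\mathcal E_\perp=\mathcal E(s-s_u,g-g_u)=\mathcal E-\mathcal E_u,\\
I=2\mu_+(s_u,g_u)_{-1},\qquad\mathcal N=\|s_u\|_{-1}^2+\mu_+^2\|g_u\|_{-1}^2 .
\end{gather*}
Then $|I|\le\mathcal N$ and $\mathcal N\ge c\mathcal E_u$. On $\operatorname{ran}\Pi$ we have $-\mu^2\le\cH\le-\mu_+^2$. Hence
\[
\mathcal E_u'\ge4\mu_-^2(s_u,g_u)_{-1}-C(\alpha\mathcal E\cD)^{1/2},\qquad I'\ge2\mu_+\mathcal N-C(\alpha\mathcal E\cD)^{1/2}.
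\]
On $\ker\Pi$ we have $\cH\ge-\mu_-^2$, so that $2\mu_-(s-s_u,g-g_u)_{-1}\le\mathcal E_\perp$. Together with \eqref{Eprime} this gives
\[
\mathcal E_\perp'\le2\mu_-\mathcal E_\perp-c\cD+C\alpha\mathcal E+C(\alpha\mathcal E\cD)^{1/2}.
\]

\textit{Step 3: The Chetaev function.} Let $J=I-\mathcal E_\perp$. By Step 2, Young's inequality and Lemma~\ref{gap},
\[
J'-(\mu_++\mu_-)J\ge(\mu_+-\mu_-)(\mathcal N+\mathcal E_\perp)-C\alpha\mathcal E\ge(c\alpha^{3/2}-C\alpha)\mathcal E\ge0
\]
for large $\alpha$. Since $J(0)=2\mu_+^2\|g_0\|_{-1}^2>0$, we obtain $I(\tau)\ge J(0)e^{2\mu_-\tau}$. Finally, $|(g,\hat g)_{-1}|\le\|\psi\|_1\|\hat\chi/\gamma\|_{-1}$. So $I\le C_\alpha\|(v,q)\|_\HH^2$ with a constant independent of $\tau$. The growth bound is therefore at least $\mu_-\ge c\alpha^2$. \qed

\subsection{Proof of Theorem~\ref{thmA}}
The first assertion follows from Propositions~\ref{branch} and~\ref{instA}. For the second, note that the pairs $(u_0,Q_1)$ with $u_0\in C^\infty_{c,\sigma}$ and $Q_1\in H^2$ satisfying \eqref{bc} are dense in $\mathcal X$. Fix an admissible $A$, a point $x_0\in\Omega$, and $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$. Put $\eta_R=\eta((\cdot-x_0)/R)$ and
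\[
Q_0=(1-\eta_R)Q_1+\eta_RAN(\cdot-x_0).
\]
For small $R$ the data $(u_0,Q_0)$ contain a hedgehog of amplitude $A$. Moreover $\|Q_0-Q_1\|_{H^1}^2\le CR+C\|\nabla Q_1\|^2_{L^2(B_{2R}(x_0))}\to0$ as $R\to0$. \qed

\section{Physical amplitudes and proof of Theorem~\ref{thmB}}\label{sec:phys}

In our normalization the hypotheses of Theorem~\ref{thmB} say that $k_0\le\nu\le k_1$ and that $\lambda$ is large. In this section $Q_*$, $B_*$, $K$ and $\rho$ are taken at $t=1$.

\subsection{The ideal operator}
In this subsection $\xi=1$ and $A=\frac{19}{34}$. For $v,\varphi\in H^2_\sigma(\R^3)$ let
\[
\fa(v,\varphi)=(\nabla B_*v,\nabla B_*\varphi)-K(B_*v,\varphi).
\]

\begin{lemma}\label{ell}
The operator $v\mapsto(B_*v,\dive v)$ is uniformly elliptic, in the sense that its principal symbol is uniformly injective. The form $\fa$ is symmetric, closed and bounded below in $L^2_\sigma(\R^3)$. The negative spectrum of the associated operator $\cH$ is discrete.
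\end{lemma}

\begin{proof}
For $\xi=1$ and divergence free $\varphi$ we have
\begin{equation}\label{B1}
B(Q)\varphi=-(\varphi\cdot\nabla)M+\nabla\varphi\,M+M\nabla\varphi^T-2(M:\nabla\varphi)M .
\end{equation}
The matrices $M=Q_*+\frac13\I$ range in a compact set of positive definite matrices. Suppose that $k\ne0$, $y\cdot k=0$ and $y\otimes Mk+Mk\otimes y=2(y\cdot Mk)M$. The left-hand side has rank at most two, so both sides vanish, and $y=0$. This proves ellipticity. Interior elliptic estimates, summed over unit balls, show that $v\in L^2_\sigma$ and $\nabla B_*v\in L^2$ imply $v\in H^2$, with $\|v\|_{H^2}\le C(\|\nabla B_*v\|+\|v\|)$.

Formula \eqref{B1} is the infinitesimal form of the action
\[
M\mapsto\frac{\nabla\Phi\,M\,\nabla\Phi^T}{\tr(\nabla\Phi\,M\,\nabla\Phi^T)}\circ\Phi^{-1}
\]
of the group of volume preserving diffeomorphisms $\Phi$. For $v,\varphi\in C^\infty_{c,\sigma}$, the difference $B'(Q_*)[B_*v]\varphi-B'(Q_*)[B_*\varphi]v$ therefore equals $B_*[v,\varphi]$ up to sign. The Lie bracket $[v,\varphi]$ is divergence free, so Lemma~\ref{equil} shows that $\fa$ is symmetric.

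By \eqref{K}, $\fa(v,v)\ge\frac12\|\nabla B_*v\|^2-C\|\rho^{-2}v\|^2$. The map $v\mapsto\rho^{-2}v$ is compact from $H^2$ to $L^2$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{neg}
The operator $\cH$ has a negative eigenvalue.
\end{lemma}

\begin{proof}
As $\ell\to\infty$, $Q_*(\ell\,\cdot)\to AN$ smoothly away from $0$. By scaling it suffices to find $v\in C^\infty_{c,\sigma}(\R^3\setminus\{0\})$ for which the integral of
\[
j(v)=|\nabla q|^2+\frac{6A}{r^2}\,N:B'(AN)[q]v,\qquad q=B(AN)v,
\]
is negative. Here we used $\Delta N=-6N/r^2$.

Fix $P\in\So$ with $|P|^2=\frac{15}2$ and put $p=n\cdot Pn$. Consider
\[
v=2\curl\bigl(r^{-1/2}Px\times x\bigr)=r^{1/2}(5Pn+pn).
\]
Then $j(v)$ is homogeneous of degree $-3$. We show that its mean over the unit sphere is negative. This is enough. Indeed, cut off the vector potential on $\frac12<r<1$ and on $\ell<r<2\ell$. The integral of $j$ is then a negative multiple of $\log\ell$, up to a bounded error.

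\textit{Step 1: The tensor $q$.} Let $X=Pn-pn$ and $Y_1=X\otimes n+n\otimes X$. Define $Y_2$ by $P=\frac32pN+Y_1+Y_2$, so that $Y_2$ is traceless and $Y_2n=0$. The means of $p^2$, $|X|^2$ and $|Y_2|^2$ over the sphere are $1$, $\frac32$ and $3$. At $r=1$,
\[
\nabla v=\tfrac92pN+\tfrac52X\otimes n+7n\otimes X+5Y_2,\qquad(v\cdot\nabla)N=5Y_1 .
\]
The eigenvalues of $M=AN+\frac13\I$ are $m_1=\frac13(1+2A)=\frac{12}{17}$ in the direction $n$ and $m_2=\frac13(1-A)=\frac5{34}$ on $n^\perp$. By \eqref{B1}, at $r=1$,
\[
q=9m_1(1-A)\,pN+\bigl(12m_2-\tfrac52m_1\bigr)Y_1+10m_2Y_2 .
\]
The value of $A$ was chosen so that the middle coefficient vanishes. Thus
\[
q=r^{-1/2}(\psi_0\,pN+\psi_2Y_2),\qquad\psi_0=\tfrac{810}{289},\quad\psi_2=\tfrac{25}{17}.
\]

\textit{Step 2: The first term of $j$.} For a unit tangent vector $e$ of the sphere,
\begin{align*}
\p_e(pN)&=2(X\cdot e)N+p\,(e\otimes n+n\otimes e),\\
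\p_eY_2&=(X\cdot e)(\I-n\otimes n)-e\otimes X-X\otimes e-n\otimes Y_2e-Y_2e\otimes n .
\end{align*}
Summed over an orthonormal tangent basis, the squares are $\frac83|X|^2+4p^2$ and $4|X|^2+2|Y_2|^2$, and the mixed product vanishes. The means of the squares are $8$ and $12$. Adding the radial derivative, we find that the mean of $|\nabla q|^2$ is
\[
\tfrac{49}6\psi_0^2+\tfrac{51}4\psi_2^2<93 .
\]

\textit{Step 3: The second term of $j$.} By \eqref{B1},
\[
B'(AN)[q]v=-(v\cdot\nabla)q+\nabla v\,q+q\nabla v^T-2A(N:\nabla v)q-2(q:\nabla v)M .
\]
At $r=1$ we have $N:q=\frac23\psi_0p$, $N:\nabla v=3p$ and $q:\nabla v=3\psi_0p^2+5\psi_2|Y_2|^2$. Since $Y_1:q=0$,
\[
N:(v\cdot\nabla)q=v\cdot\nabla(N:q)=\tfrac23\psi_0\bigl(10|X|^2-3p^2\bigr).
\]
Moreover $N:(\nabla v\,q+q\nabla v^T)=4\psi_0p^2-\frac23q:\nabla v$ and $N:M=\frac23A$. So the mean of $N:B'(AN)[q]v$ is
\[
-8\psi_0+4\psi_0-4A\psi_0-\tfrac23(1+2A)(3\psi_0+15\psi_2)=-(6+8A)\psi_0-10(1+2A)\psi_2 .
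\]
As $A>\frac12$, this is less than $-10\psi_0-20\psi_2<-57$. Therefore the mean of $j(v)$ is less than $93-3\cdot57<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
By Proposition~\ref{branch} it suffices to show that the hedgehog is unstable for small $\eps_0$. Suppose this is false. Then there are parameters $\xi_k\to1$, $A_k\to\frac{19}{34}$, $\eps_k=\lambda_k^{-1/2}\to0$, and viscosities $k_0\le\nu_k\le k_1$, for which the growth bound is not positive. An index $k$ marks the corresponding objects, and $B_*,K,\fa,\cH$ refer to the limit values.

We replace $v$ by $\eps_kv$ and use the norm $\|w\|^2=\|v\|^2+\|\nabla q\|^2$ on the complexification of $\HH$. The resolvent $(z-\eps_k\cL_k)^{-1}$ is holomorphic in $\{\Rea z>0\}$.

\textit{Step 1: The resolvent equation.} Let $\Lambda=\frac12x\cdot\nabla$. If $(z-\eps_k\cL_k)w=f=(f_1,f_2)$, then $w=(v,q)\in\VV$ and, for $\varphi\in C^\infty_{c,\sigma}$,
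\begin{equation}\label{res}
\begin{gathered}
zq-B_{*,k}v-\eps_k(\Delta q+\Lambda q)=f_2,\\
(zv-f_1,\varphi)-(\Delta q,B_{*,k}\varphi)-K_k(q,\varphi)=\eps_k\bigl[(\Lambda v+\tfrac12v,\varphi)-(\nu_k(Q_{*,k})D(v),D(\varphi))\bigr].
\end{gathered}
\end{equation}
In addition,
\begin{equation}\label{resenergy}
\Rea z\,\|w\|^2+c\,\eps_k\bigl(\|\nabla v\|^2+\|\Delta q\|^2\bigr)\le\|f\|\|w\|+C\|\nabla q\|\,\|\rho^{-2}v\| .
\end{equation}
To see this, write \eqref{lin} and \eqref{linenergy} in similarity variables for the continuously differentiable orbit of $w$. Average over $0<\tau<\tau'$ and let $\tau'\to0$. The term $K_k$ is continuous on $\HH$ by the second bound in \eqref{K}, and the dissipation is convex and lower semicontinuous.

Suppose now that $z_k\to z$ with $\Rea z>0$, that $w_k\rightharpoonup w$, and that $(z_k-\eps_k\cL_k)w_k\to(f_1,0)$. By \eqref{resenergy}, $\eps_k(\|\nabla v_k\|^2+\|\Delta q_k\|^2)$ is bounded. So we can pass to the limit in \eqref{res}, and we obtain $zq=B_*v$. By Lemma~\ref{ell}, $v\in H^2_\sigma$ and
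\begin{equation}\label{limit}
z^2(v,\varphi)+\fa(v,\varphi)=z(f_1,\varphi)\qquad\text{for all }\varphi\in H^2_\sigma .
\end{equation}
The first equation of \eqref{res} also shows that $B_{*,k}v_k$ is bounded in $L^2_{\rm loc}$. The ellipticity in Lemma~\ref{ell} persists uniformly for large $k$, so $v_k$ is bounded in $H^1_{\rm loc}$. Consequently
\begin{equation}\label{strong}
\rho^{-2}v_k\to\rho^{-2}v\quad\text{in }L^2 .
\end{equation}

\textit{Step 2: A uniform bound.} By Lemma~\ref{neg} there are $z_0>0$ and $v_0\neq0$ with $\cH v_0=-z_0^2v_0$. By Lemma~\ref{ell} there is a circle in $\{\Rea z>0\}$, centered at $z_0$, on which $-z^2$ is never an eigenvalue of $\cH$. We claim that the resolvents are bounded on this circle, uniformly in $k$. Otherwise, along a subsequence, there are $z_k$ on the circle and $w_k$ with $\|w_k\|=1$ and $(z_k-\eps_k\cL_k)w_k\to0$. We may assume that $z_k\to z$ and $w_k\rightharpoonup w$. Then \eqref{limit} gives $v=0$. By \eqref{strong} and \eqref{resenergy}, $w_k\to0$ strongly, which is impossible.

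\textit{Step 3: Conclusion.} By the maximum principle the resolvents are also uniformly bounded at $z_0$. So a subsequence of $(z_0-\eps_k\cL_k)^{-1}(v_0,0)$ converges weakly. Its limit satisfies \eqref{limit} with $z=z_0$ and $f_1=v_0$. Taking $\varphi=v_0$ and using the symmetry of $\fa$, we get $0=z_0\|v_0\|^2$. This contradiction completes the proof. \qed

\end{document}
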